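\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\depth}{\operatorname{depth}}

\begin{document}
\title{The arrangement of the ovals of a random plane curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the ovals of a random curve of degree $d$ in the real Fubini--Study ensemble are nested. If $N_m$ is the number of ovals that contain at least $m$ others, we prove that
$$c\,\frac{d^2}{m}\le \EE N_m\le C\,\frac{d^2\log^8(m+1)}{m},\qquad 1\le m\le cd^2.$$
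This determines the tail exponent of the limiting law of nesting trees of Sarnak and Wigman. We also prove that almost all ovals have depth at least $c\log d$, and that the energy of the curve exceeds $d^{2+c}$ with probability tending to one. This disproves the conjecture of Lerario and Lundberg on the random version of Hilbert's sixteenth problem.
\end{abstract}
\maketitle

\section{Introduction}

A smooth real curve $\cC$ of degree $d$ in $\RP^2$ is a union of circles. All of them, with one exception when $d$ is odd, bound a disk and are called \emph{ovals}. Harnack's theorem settles how many ovals there can be. Hilbert's sixteenth problem asks how they can lie inside one another.

Both questions can be asked of a random curve. Let $W$ be the space of real ternary forms of degree $d$ with the scalar product of $L^2(S^2)$, and let $f$ be a standard Gaussian vector in $W$. This is the \emph{real Fubini--Study ensemble}, and a \emph{random curve} is the zero set $\cC\subset\RP^2$ of $f$. It has on the order of $d^2$ ovals, as was observed by Sarnak following Nazarov and Sodin \cite{NS}, and proved in all dimensions by Lerario and Lundberg \cite{LL}.

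Lerario and Lundberg left the arrangement open, and proposed a statistic to measure it. The \emph{depth} of an oval is one plus the number of ovals containing it, and an oval is \emph{empty} if it contains no other. Their \emph{energy}, defined recursively in \cite[\S1.1]{LL}, equals
$$h(\cC)=\sum_{O\text{ empty}}2^{\depth(O)}.$$
They conjectured that $\log\EE h(\cC)/\log d\to2$, so that nesting would not affect the exponent. Our first theorem shows that it does. Throughout, $d$ is large and $c,C$ are positive absolute constants that may change from line to line.

\begin{thm}\label{thm:depth}
A random curve of degree $d$ has the following properties.
\begin{itemize}
\item[(i)] The expected number of ovals of depth less than $c\log d$ is at most $Cd^{2-c}$.
\item[(ii)] With probability at least $1-Cd^{-c}$ we have $h(\cC)\ge d^{2+c}$. In particular
$$\liminf_{d\to\infty}\frac{\log\EE h(\cC)}{\log d}>2.$$
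\item[(iii)] For every $\varepsilon>0$, the expected maximal depth is at most $C_\varepsilon d^\varepsilon$.
\end{itemize}
\end{thm}

The second theorem describes the nesting at all scales, from ovals containing one other oval to ovals containing a fixed fraction of the curve. Let $N_m$ be the number of ovals that contain at least $m$ other ovals.

\begin{thm}\label{thm:zipf}
For $1\le m\le cd^2$,
$$c\,\frac{d^2}{m}\le\EE N_m\le C\,\frac{d^2\log^8(m+1)}{m}.$$
The upper bound holds for all $m\ge1$.
\end{thm}

Since $\sum_m N_m=\sum_O(\depth(O)-1)$, the two theorems show that most ovals have depth between $c\log d$ and $\log^{10}d$. By comparison, B\'ezout's theorem allows depth $d/2$.

\subsection{The limiting laws of Sarnak and Wigman}

The regions inside an oval form a rooted tree $T$, whose number of vertices $|T|$ is one more than the number of ovals inside. Let $d\to\infty$ through even values, so that $f$ is a band-limited function on $\RP^2$. Nazarov and Sodin \cite{NS2} proved that $b_0(\cC)/d^2$ converges in probability to a constant $\beta>0$. Sarnak and Wigman \cite[Theorem 1.1]{SW} proved that the empirical distribution of the trees $T$ converges in probability, in total variation, to a probability measure $\mu_X$ that charges every finite rooted tree. They also considered the law $\mu_\Gamma$ of one plus the degree of the root, which is the limiting distribution of the number of boundary components of a region. They noted that its mean is at most $2$.

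\begin{cor}\label{cor:SW}
For all $m\ge1$,
$$\frac cm\le\mu_X\{|T|>m\}\le\frac{C\log^8(m+1)}{m}.$$
The mean of $\mu_\Gamma$ is exactly $2$, and $\sum_{k\ge m}k\,\mu_\Gamma(k)\le Cm^{-c}$.
\end{cor}

\subsection{Earlier work}

Bogomolny and Schmit \cite{BS} predicted that nodal lines of random waves behave like the interfaces of critical percolation. Theorem \ref{thm:zipf} is the counterpart of the Zipf law of Cardy and Ziff \cite{CZ} for the areas enclosed by those interfaces. The mean of $\mu_\Gamma$ was related to percolation in \cite{BMW2}.

For the Kostlan ensemble, Diatta and Lerario \cite{DL} showed that very deep nests are exponentially rare, and Bayraktar and Ki\c sisel \cite{BKi} found many nests of depth of order $\log\log d$. Crossing estimates for that ensemble and its scaling limit are due to Beffara and Gayet \cite{BG} and to Beliaev, Muirhead and Wigman \cite{BMW}; see also \cite{MV}. These estimates need correlations that are essentially nonnegative and decay quickly. Our covariance converges after scaling to $2J_1(r)/r$, which oscillates and decays only like $r^{-3/2}$. Without positive correlations, Muirhead, Rivera and Vanneuville \cite{MRV} established the phase transition by working at nonzero levels.

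Our proofs use the barrier of \cite{NS,LL} in a different way. We build a barrier that is \emph{positive} and decays rapidly. For the lower bounds, it gives substitutes for positive association and independence, through the stochastic control method that Lehec \cite{Le} used for the Brascamp--Lieb inequality and its reverse. Related inequalities for Gaussian vectors appear in \cite{CDP}. These substitutes are enough to run a version of Tassion's crossing argument \cite{T}. For the upper bounds, we split off from $f$ a sum of barriers with independent coefficients and apply the van den Berg--Kesten inequality conditionally on the remainder. The main point there is to bound the negative moments of a conditional crossing probability.

\begin{remark}
We do not determine the exponent of the energy, nor do we prove a polynomial upper bound for it. We expect that the logarithm in Theorem \ref{thm:zipf} can be removed. If the large ovals behave like the loops of $\mathrm{CLE}_6$, the formula of \cite{SSW} predicts $\EE h(\cC)=d^{25/12+o(1)}$. This is only a heuristic.
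\end{remark}

\subsection{Plan of the paper}
Section 2 illustrates the control method in a toy model. Section 3 states five lemmas and deduces Theorem \ref{thm:depth}. Section 4 proves Theorem \ref{thm:zipf} and Corollary \ref{cor:SW}. The three main lemmas are proved in Section 5, and Section 6 discusses other ensembles. The Appendix contains the two local lemmas and the standard facts that we quote.

\section{A toy model proof: Gaussian vectors}

Let $X$ be a standard Gaussian vector in a Euclidean space $(V,\|\cdot\|)$, realized as the value at time $1$ of a Brownian motion. The formula of Bou\'e and Dupuis \cite{BD} states that, for bounded measurable $\phi$ and $\lambda>0$,
\begin{equation}\label{BD}
\lambda\log\EE e^{\phi(X)/\lambda}=\sup_u\EE\Big[\phi\Big(X+\int_0^1u_t\,dt\Big)-\frac\lambda2\int_0^1\|u_t\|^2dt\Big].
\end{equation}
The supremum is over progressively measurable, square integrable processes $u$, which we call \emph{drifts}.

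Suppose that $V=\RR^N$ and that $\|\cdot\|$ is comparable to the standard norm. The coordinates of $X$ may then be negatively correlated, so positive association can fail. Let $\phi_1,\phi_2$ be increasing in each coordinate. Given drifts $u^1,u^2$, put $v=|u^1|+|u^2|$ coordinatewise. This drift does at least as well as $u^i$ for $\phi_i$, and $\|v\|^2\le\lambda(\|u^1\|^2+\|u^2\|^2)$ for a constant $\lambda$ independent of $N$. Hence \eqref{BD} gives
$$\EE e^{\phi_1+\phi_2}\ge\big(\EE e^{\phi_1/\lambda}\big)^\lambda\big(\EE e^{\phi_2/\lambda}\big)^\lambda.$$
For increasing events this says $\PP(A\cap B)\ge(\PP(A)\PP(B))^\lambda$.

The absolute value of a polynomial is not a polynomial. In the real problem we replace it by a larger combination of positive barriers.

\section{Proof of Theorem \ref{thm:depth}}

We work on the sphere $S$ of radius $d$, and regard $u\in W$ as the function $y\mapsto u(y/d)$ on $S$. We normalize $\|u\|^2=\int_Su^2$, which does not change the law of the curve. Then $f(y)$ and the two components of $\nabla f(y)$ are independent, with variances between $c$ and $C$. Let $Z\subset S$ be the zero set of $f$, which is almost surely smooth.

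We write $B(x,r)$ for a ball and $A(x;r,R)$ for an annulus in $S$. A \emph{cap} is a ball of radius $d/10$. Fix a maximal $1$-separated set $\{x_j\}\subset S$. The closed unit balls $Q_j$ around these points cover $S$, and we call them \emph{cells}.

An oval of $\cC$ lifts to two antipodal circles of $Z$. If a circle of $Z$ lies in a ball of radius at most $d$, it projects to an oval, and the disk it bounds in that ball projects onto the interior of the oval. We use this without further comment.

\begin{lemma}[Existence of a positive barrier]\label{lem:barrier}
For every $j$ there is $\psi_j\in W$ such that $\psi_j\ge1$ on $Q_j$, $\psi_j\ge0$ on $B(x_j,d)$, and
$$|\psi_j(y)|\le C\exp\Big(-c\sqrt{\dist(y,\{x_j,-x_j\})}\Big).$$
\end{lemma}

A \emph{pattern} is a pair $(D_+,D_-)$ of subsets of a cap, possibly empty, at distance at least $L$ from each other. The absolute constant $L$ is chosen in Section \ref{sec:corr}. The \emph{support} of the pattern is $D_+\cup D_-$. A function $F$ on $W$ is \emph{increasing} for the pattern if $F(u)\le F(v)$ whenever $u\le v$ on $D_+$ and $u\ge v$ on $D_-$. An event is increasing if its indicator is.

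\begin{lemma}[Correlation inequalities]\label{lem:corr}
There is an absolute constant $\Lambda$ with the following properties.
\begin{itemize}
\item[(a)] If the events $E_1,\dots,E_n$ are increasing for the same pattern, then
$$\PP\Big(\bigcap E_i\Big)\ge\prod\PP(E_i)^{n\Lambda}.$$
\item[(b)] If $F_1,\dots,F_n:W\to[0,1]$ are measurable and increasing for patterns whose supports are at mutual distance greater than $2$, then
$$\EE\prod F_i\le\prod\big(\EE F_i^\Lambda\big)^{1/\Lambda}.$$
\end{itemize}
\end{lemma}

A \emph{circuit} in an annulus is a closed curve separating its two boundary circles. A set is \emph{positive} if $f>0$ on it, and \emph{negative} if $f<0$ on it.

\begin{lemma}[Circuits]\label{lem:circ}
There is $\kappa\in(0,1/100)$ such that, for $100\le r\le\kappa d$, the annulus $A(x;r,2r)$ contains a positive circuit with probability at least $c$.
\end{lemma}

The last two lemmas are upper bounds. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

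\begin{lemma}[Local count]\label{lem:local}
Let $n_j$ be the number of components of $Z$ that meet $Q_j$. Then $\PP\{n_j>Ct^2\}\le Ce^{-t}$ for $t\ge1$.
\end{lemma}

\begin{lemma}[Long components]\label{lem:long}
Let $K(x,r)$ be the number of components of $Z$ that meet $B(x,r)$ and have diameter at least $r$. For every $q\ge1$ and $2\le r\le d$,
$$\|K(x,r)\|_q\le C_q\log^6r.$$
\end{lemma}

We now assume these lemmas. Put $r_0=\max(100,L)$. For $r_0\le r\le\kappa d/6$, let $\cO(x,r)$ be the event that $A(x;r,2r)$ contains a positive circuit and $A(x;3r,6r)$ contains a negative one. On this event an oval in $A(x;r,6r)$ surrounds $B(x,r)$. Lemma \ref{lem:circ}, the symmetry $f\mapsto-f$ and Lemma \ref{lem:corr}(a) give
\begin{equation}\label{oval}
\PP(\cO(x,r))\ge c.
\end{equation}

Consider $n$ such events $\cO_i$ whose annuli $A(x;r,6r)$ are at mutual distance greater than $2$. The function $\exp(-1_{\cO_i})$ is increasing for the pattern of $\cO_i$ with the two signs exchanged. Lemma \ref{lem:corr}(b) and \eqref{oval} give $\EE\exp(-\sum1_{\cO_i})\le e^{-cn}$. By Markov's inequality there is an absolute $c_0>0$ such that
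\begin{equation}\label{many}
\PP\{\text{fewer than $c_0n$ of the events $\cO_i$ occur}\}\le e^{-c_0n}.
\end{equation}
Apply this to the events $\cO(x_j,10^ir_0)$. For $2\le r\le\kappa d$ we obtain
\begin{equation}\label{nest}
\PP\{\text{fewer than $c\log r$ ovals in $B(x_j,r)$ surround $Q_j$}\}\le Cr^{-c}.
\end{equation}

\emph{Part (i).} If an oval meets $Q_j$, it lies inside every oval that surrounds $Q_j$. Let $E_j$ be the event in \eqref{nest} with $r=\kappa d$. The number of ovals of depth less than $c\log d$ is then at most $\sum_jn_j1_{E_j}$. There are $O(d^2)$ cells, and $\|n_j\|_2\le C$ by Lemma \ref{lem:local}. The Cauchy--Schwarz inequality bounds the expectation by $Cd^{2-c}$.

\emph{Part (ii).} Place $cd^2$ balls of radius $6r_0$ in a cap, at mutual distance greater than $2$. A ball that contains an oval contains an empty oval. By \eqref{many}, there are at least $cd^2$ empty ovals with probability at least $1-e^{-cd^2}$. By part (i) and Markov's inequality, half of them have depth at least $c\log d$ with probability at least $1-Cd^{-c}$. On this event $h(\cC)\ge cd^2\,2^{c\log d}$.

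\emph{Part (iii).} Lift a nest to $S$ and choose a point $x$ inside its innermost oval. Let $r\in[2,d/2]$ be a power of $2$. The ovals of the nest with diameter in $[r,2r)$ lie in $B(x,2r)$, so they are counted by a bounded number of the variables $K(x_j,r)$. Those of diameter less than $2$ are counted by a bounded number of the $n_j$. Those of diameter at least $d/4$ are counted by a bounded number of the $K(x_j,d/4)$. The maximum of $O(d^2)$ variables has expectation at most $Cd^{2/q}$ times their largest $L^q$ norm. So the expected maximal depth is at most $C_qd^{2/q}\log^7d$ for every $q$. \qed

\section{Proof of Theorem \ref{thm:zipf}}

\emph{Lower bound.} Let $r=M\sqrt m$, where $M$ is a large absolute constant. If $m\le cd^2$ with $c$ small, then $r\le\kappa d/6$. The ball $B(x,r)$ contains at least $cr^2$ balls of radius $6r_0$ at mutual distance greater than $2$. For $M$ large, \eqref{many} shows that $B(x,r)$ contains $m$ ovals, except on an event whose probability is less than half the constant in \eqref{oval}. Thus, with probability at least $c$, some oval in $B(x,6r)$ contains $m$ others. A cap contains $c(d/r)^2$ disjoint balls of radius $6r$, so $\EE N_m\ge cd^2/m$.

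\emph{Upper bound.} By Harnack's theorem we may assume that $m$ is large and $m\le d^2$. Put $r=\varepsilon\sqrt m/\log m$, where $\varepsilon$ is a small absolute constant. Cover $S$ by $O((d/r)^2)$ balls $B(x,r)$. By Lemma \ref{lem:long}, the expected number of components of diameter at least $r$ is at most $C(d/r)^2\log^6r$.

An oval of smaller diameter lies, with its interior, in one of the balls $B=B(x,2r)$. Let $n(B)$ be the number of components meeting $B$. If the oval contains $m$ others, then $n(B)\ge m$. One of the $O(r^2)$ cells meeting $B$ then has $n_j\ge c\varepsilon^{-2}\log^2m$. For $\varepsilon$ small, Lemma \ref{lem:local} shows that this has probability at most $Cm^{-2}$. Since $\|n(B)\|_2\le Cr^2$, we get
$$\EE\big[n(B)1_{\{n(B)\ge m\}}\big]\le Cr^2/m\le C.$$
Altogether $\EE N_m\le C(d/r)^2\log^6r\le Cd^2m^{-1}\log^8m$. \qed

\begin{proof}[Proof of Corollary \ref{cor:SW}]
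In \cite{SW} the tree of an oval is taken on whichever side is smaller. This differs from our convention only for ovals that contain about half of all ovals or more. There are $O(d)$ of these, so the limit is the same.

For fixed $m$, the ratio $N_m/d^2$ converges in probability to $\beta\mu_X\{|T|>m\}$. It is bounded, so it converges in mean. The first statement now follows from Theorem \ref{thm:zipf}.

Let $k(O)$ be the number of ovals immediately inside $O$, which is the degree of the root. The sum $\sum_Ok(O)$ counts the ovals of depth at least $2$, so $d^{-2}\EE\sum_Ok(O)\to\beta$ by Theorem \ref{thm:depth}(i).

Put $r=m^{1/8}$, and suppose that an oval meeting $Q_j$ lies immediately inside an oval $O$ with $k(O)\ge m$. Then either no oval in $B(x_j,r)$ surrounds $Q_j$, or $O$ lies in $B(x_j,r)$ and this ball contains $m$ ovals. By \eqref{nest} and Markov's inequality, these events have total probability at most $Cr^{-c}+Cr^2/m$. As in the proof of Theorem \ref{thm:depth}(i),
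$$\EE\sum_Ok(O)1_{\{k(O)\ge m\}}\le Cd^2m^{-c}.$$
Letting $d\to\infty$ gives $0\le1-\sum_{k<m}k\,\mu_\Gamma(k+1)\le Cm^{-c}$. This proves both statements about $\mu_\Gamma$.
\end{proof}

\section{Proofs of Lemmas}

We use two estimates throughout. First,
\begin{equation}\label{synth}
\Big\|\sum b_j\psi_j\Big\|^2\le C\sum b_j^2.
\end{equation}
This follows from the Cauchy--Schwarz inequality, since Lemma \ref{lem:barrier} gives $\sum_j|\psi_j(y)|\le C$ and $\int|\psi_j|\le C$. Second,
\begin{equation}\label{sample}
\sum_j\sup_{Q_j}u^2\le C\|u\|^2,\qquad \EE\|f\|^2_{C^2(B(x,4))}\le C.
\end{equation}
Indeed, interior elliptic estimates and the Sobolev inequality give
$$\|u\|^2_{C^2(B(x,4))}\le C\sum_{k=0}^2\int_{B(x,5)}|\Delta^ku|^2,$$
and the eigenvalues of $-\Delta$ on $W$ are at most $2$.

\subsection{Proof of Lemma \ref{lem:corr}}\label{sec:corr}

Given a pattern, let $J_\pm$ index the cells that meet $D_\pm$, and put $J=J_+\cup J_-$.

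\begin{claim}
There is a continuous map $\Gamma:W\to W$ such that
$$\Gamma u\ge|u|\text{ on }D_+,\qquad \Gamma u\le-|u|\text{ on }D_-,\qquad \|\Gamma u\|^2\le C\sum_{j\in J}\sup_{Q_j}u^2.$$
\end{claim}

\begin{proof}
All the $\psi_j$ with $j\in J$ are nonnegative on all the cells $Q_i$ with $i\in J$. Define $T_{ij}=\sup_{Q_i}\psi_j$ if one of $i,j$ is in $J_+$ and the other is in $J_-$, and $T_{ij}=0$ otherwise. By Lemma \ref{lem:barrier} we can choose $L>2$ so large that every row sum and column sum of $T$ is at most $1/2$. Then $T$ has norm at most $1/2$ on $\ell^2(J)$.

Let $a_j=\sup_{Q_j}|u|$ and $b=\sum_{k\ge0}T^ka$. Then $b\ge0$ and $|b|\le2|a|$. Put
$$\Gamma u=\sum_{j\in J_+}b_j\psi_j-\sum_{j\in J_-}b_j\psi_j.$$
On a cell $Q_i$ with $i\in J_+$ we have $\Gamma u\ge b_i-(Tb)_i=a_i$. The case $i\in J_-$ is symmetric. The norm bound follows from \eqref{synth}.
\end{proof}

Choose $\Lambda$ to be the product of the constants in the Claim and in \eqref{sample}. Let $F_i$ take values in $[0,1]$. Replacing $F_i$ by $\max(F_i,\varepsilon)$ and letting $\varepsilon\to0$ at the end, we may assume that $\phi_i=\log F_i$ is bounded.

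For (a), take arbitrary drifts $u^1,\dots,u^n$ and set $v=\sum_i\Gamma u^i$. For each $i$ we have $v_t\ge u^i_t$ on $D_+$ and $v_t\le u^i_t$ on $D_-$. Hence $\phi_i(f+\int v)\ge\phi_i(f+\int u^i)$. Also $\|v_t\|^2\le n\Lambda\sum_i\|u^i_t\|^2$. Using $v$ in \eqref{BD} gives
$$\log\EE\prod F_i\ge\sum_i\EE\Big[\phi_i\Big(f+\int u^i\Big)-\frac{n\Lambda}2\int\|u^i\|^2\Big].$$
The supremum of the right side over the $u^i$ is $n\Lambda\sum_i\log\EE F_i^{1/(n\Lambda)}$. Taking $F_i=1_{E_i}$ proves (a).

For (b), let $\Gamma_i$ be the map attached to the $i$th pattern. No cell meets two of the supports, so $\sum_i\|\Gamma_iu\|^2\le\Lambda\|u\|^2$. For any drift $u$, put $v^i=\Gamma_iu$. Then
$$\EE\Big[\sum_i\phi_i\Big(f+\int u\Big)-\frac12\int\|u\|^2\Big]\le\sum_i\EE\Big[\phi_i\Big(f+\int v^i\Big)-\frac1{2\Lambda}\int\|v^i\|^2\Big].$$
By \eqref{BD} the right side is at most $\Lambda^{-1}\sum_i\log\EE F_i^\Lambda$. Taking the supremum over $u$ proves (b). \qed

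\subsection{Proof of Lemma \ref{lem:circ}}

We adapt the argument of Tassion \cite{T}. All figures in this proof lie in a cap. When we \emph{combine} events asserting the existence of positive paths, we mean that we apply Lemma \ref{lem:corr}(a) with $D_-=\emptyset$.

Rectangles are drawn in the gnomonic chart at their center, so their sides are arcs of great circles and they have the usual symmetries. We take $\kappa$ so small that each figure built below from rectangles of size comparable to $s$ differs locally from its Euclidean model by less than $s/100$.

Let $p(s)$ be the probability that a positive path crosses $[-\frac32s,\frac32s]\times[-s,s]$ in the long direction. By invariance it does not depend on the position of the rectangle.

Call $[-s,s]^2$ the square of size $s$. Almost surely $Z$ is transverse to its sides and avoids its corners. Then there is either a positive left-right crossing or a negative top-bottom crossing, but not both. By symmetry each has probability $1/2$.

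Parametrize the vertical sides by arclength $y$ from their midpoints. Let $a(s)$ be the infimum of those $a\ge0$ for which, with probability at least $1/4$, a positive path in the square joins the left side to the part $|y|\le a$ of the right side. Then $a(s)\le s$.

\smallskip
\emph{Step 1. If $p(s)\ge\eta$ and $10s\le r\le Ms$, then $A(x;r,2r)$ contains a positive circuit with probability at least $c(\eta,M)$.}

Place $O(M)$ points on the circle of radius $3r/2$, with consecutive distances at most $s/10$. Center two copies of the rectangle at each point, one tangential and one radial. A long crossing of a tangential rectangle meets every long crossing of the radial rectangles at the same point and at the next. Combining all these crossings gives a circuit.

\smallskip
\emph{Step 2. If $a(s)>0$ and $a(10s)\le100a(s)$, then $p(12s)\ge c_1$, where $c_1>0$ is absolute.}

Put $a=a(s)/2$. In the square of size $s$, a positive path joins the left side to the part $|y|>a$ of the right side with probability at least $1/4$. By reflection, it reaches the part $y>a$ with probability at least $1/8$. Combine the four reflected copies of this event with a top-bottom crossing. We obtain a connected positive set $P$ in the square that meets each vertical side both in $y>a$ and in $y<-a$.

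In the square of size $10s$, cut the part $|y|\le202a$ of the right side into at most $404$ intervals of length at most $a$. One of them, $I$, is joined to the left side by a positive path with probability at least $1/1616$. Position this large square so that its right side lies on the same great circle as the right side of the small square, with both squares in the same hemisphere, and with $I$ centered at the midpoint of the small side.

The path to $I$ starts outside the small square and stays in that hemisphere. It ends between two points where $P$ meets the great circle. Hence it meets $P$. The same holds for the mirror image of the large square, attached to the left side of the small one.

Combining these events gives a connected positive set of horizontal extent about $38s$, lying in a horizontal strip of height at most about $21s$. It crosses a $36s\times24s$ rectangle the long way.

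\smallskip
\emph{Step 3. Suppose that $A(x;r,2r)$ contains a positive circuit with probability at least $\eta$. If $t\ge4r$ and $a(t)<r$, then $p(6t/5)\ge c(\eta)$.}

Take two squares of size $t$ that share a side with midpoint $x$. In each of them, with probability at least $1/4$, a positive path joins the far side to a point within distance $r$ of $x$. Both paths meet the circuit. Combining the three events gives the required crossing.

\smallskip
\emph{Step 4. Induction on scales.}

By \eqref{sample}, $\sup_{Q_j}|f|\le C$ with probability at least $1/2$. Shifting $f$ by $2C\psi_j$ and using \eqref{shift} from the Appendix shows that $f>0$ on $Q_j$ with probability at least $c$. Combining a bounded number of cells gives $p(10)\ge c$. Put $c_2=\min(c_1,c)$, and call $s$ \emph{good} if $p(s)\ge c_2$. Thus $10$ is good. We show that every good $s\ge10$ is followed by a good scale in $[2s,Cs]$, as long as $s/d$ is below a small absolute constant.

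Let $r=10s$, and let $M$ be a large absolute constant. We claim that $a(t)\ge r$ for some $t\in[4r,Mr]$. Suppose not. By Steps 1 and 3, $p(6t/5)\ge c$ for all such $t$, with $c$ independent of $M$. By Step 1 and the symmetry $f\mapsto-f$, each annulus $A(x;\rho,2\rho)$ with $48r\le\rho\le Mr/2$ contains a negative circuit with probability at least $c$.

Take $\rho=48\cdot4^kr$, and apply Lemma \ref{lem:corr}(b) to the increasing events that there is no such circuit. A positive path from $B(x,r)$ to distance $Mr$ then has probability at most $CM^{-c}$. For $M$ large this is less than $1/4$, which contradicts $a(Mr)<r$. The claim follows.

We now have $a(t)\ge t/M$, while $a(10^kt)\le10^kt$ for all $k$. So the inequality $a(10^{k+1}t)>100\,a(10^kt)$ must fail for some $k\le1+\log_{10}M$. At the first such $k$ we have $a(10^kt)>0$, and Step 2 shows that $12\cdot10^kt$ is good.

Hence, for $\kappa$ small, every $r\in[100,\kappa d]$ lies in $[10s,Cs]$ for some good $s$. Step 1 completes the proof. \qed

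\subsection{Proof of Lemma \ref{lem:long}}

Fix $q$, and let $n$ be a large integer depending only on $q$. Put $s=\kappa4^{-n-1}r/3$. If $s$ is bounded in terms of $q$, the result follows from Lemma \ref{lem:local}. So we assume that $s$ is large.

Cover $B(x,r)$ by $C_q$ balls of radius $s$. A component of diameter at least $r$ that meets one of these balls crosses the concentric annulus with radii $s$ and $4^{n+1}s$. It therefore suffices to bound the number $K$ of components that cross one such annulus. Write
$$\mathbb A=A(x;s,4^{n+1}s),\qquad A^*=A(x;4s,2\cdot4^ns),\qquad A_i=A(x;4^is,2\cdot4^is),$$
for $1\le i\le n$. Let $J$ index the cells that meet $\mathbb A$, and let $J_i$ index those that meet $A_i$. The sets $J_i$ are disjoint.

\smallskip
\emph{Step 1. Splitting off independent variables.}

Define $\Psi:\RR^J\to W$ by $\Psi b=\sum b_j\psi_j$. By \eqref{synth} there is an absolute $\sigma>0$ with $\sigma^2\Psi\Psi^*\le I$. Put $G=(I-\sigma^2\Psi\Psi^*)^{1/2}$, which has norm at most $1$. We may write
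$$f=G\zeta+\sigma\sum_{j\in J}\xi_j\psi_j,$$
where $\zeta\in W$ and $\xi\in\RR^J$ are independent standard Gaussian vectors.

We truncate the barriers, in the spirit of \cite{MV}. Let $D=C_q\log^2s$. Multiply $\psi_j$ by a continuous cutoff with values in $[0,1]$ that equals $1$ on $B(x_j,D/2)$ and $0$ outside $B(x_j,D)$. Call the result $\tilde\psi_j$, and put
$$\tilde f=G\zeta+\sigma\sum_{j\in J}\xi_j\tilde\psi_j,\qquad\tau=s^{-2}.$$
Lemma \ref{lem:barrier} gives $\EE\sup_{\mathbb A}|f-\tilde f|\le C_qs^2e^{-c\sqrt D}$. If the constant in $D$ is large enough, the event $\mathcal G=\{\sup_{\mathbb A}|f-\tilde f|\le\tau\}$ fails with probability at most $s^{-4q}$.

\smallskip
\emph{Step 2. Conditional probabilities of circuits.}

Define
$$\eta_i(\zeta)=\PP\{\tilde f<-2\tau\text{ on some circuit in }A_i\mid\zeta\},\qquad\eta=\max_i\eta_i.$$
We prove that
\begin{equation}\label{negmom}
\EE\,\eta^{-2q}\le C_q.
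\end{equation}

The polynomial $3\tau\sum_{j\in J}\psi_j$ is at least $3\tau$ on $\mathbb A$, and its norm is at most $C_q\tau s\le1$. By Lemma \ref{lem:circ} and \eqref{shift}, $f<-3\tau$ on some circuit in $A_i$ with probability at least $c$. Since $\mathcal G$ fails with small probability, $\EE\eta_i\ge c$. This constant does not depend on $q$ or $n$.

We have $0<\eta_i<1$, as one sees by taking all the $\xi_j$ very negative or very positive. So we can define $Y_i=\Phi^{-1}(\eta_i)$, where $\Phi$ is the standard normal distribution function.

Replace $\zeta$ by $\zeta+w$, and put $\alpha_j=\sup_{Q_j}|Gw|$. On $A_i$ we have $|Gw|\le\sum_{j\in J_i}\alpha_j\tilde\psi_j$. Thus a circuit on which $\tilde f<-2\tau$ keeps this property if we also decrease $\xi_j$ by $\alpha_j/\sigma$ for each $j\in J_i$. Applying \eqref{shift} in $\RR^J$, and then exchanging the roles of $\zeta$ and $\zeta+w$, gives
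$$|Y_i(\zeta+w)-Y_i(\zeta)|^2\le\sigma^{-2}\sum_{j\in J_i}\alpha_j^2.$$
The $J_i$ are disjoint, so by \eqref{sample} the sum of the right sides over $i$ is at most $C\|w\|^2$. Hence each $Y_i$ is $C$-Lipschitz, and the average $\bar Y=\frac1n\sum Y_i$ is $C/\sqrt n$-Lipschitz.

Since $\EE\eta_i\ge c$, we have $\PP\{Y_i\ge-C\}\ge c$. Gaussian concentration then gives $\EE Y_i\ge-C$. Applied to $\bar Y$, it gives
$$\PP\{\bar Y<-C-y\}\le e^{-cny^2},\qquad y\ge0.$$
Finally, $\eta\ge\Phi(\bar Y)$ and $\Phi(-y)\ge ce^{-y^2}$ for $y\ge0$. So \eqref{negmom} holds once $n$ is a large enough multiple of $q$.

\smallskip
\emph{Step 3. Separated crossings.}

Call a path \emph{admissible} if it joins the two boundary circles of $A^*$ within $A^*$, and $\tilde f>-2\tau$ along it. Given $\zeta$, the existence of an admissible path is an increasing event in the independent variables $\xi_j$. Its conditional probability is at most $1-\eta$.

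Whether a given path is admissible depends only on those $\xi_j$ for which $x_j$ is within distance $D$ of the path. Let $X$ be the largest number of admissible paths at mutual distance greater than $2D$. Such paths use disjoint sets of variables, so the van den Berg--Kesten inequality gives
$$\PP\{X\ge k\mid\zeta\}\le(1-\eta)^k.$$
Together with \eqref{negmom}, this gives $\|X\|_{2q}\le C_q$.

\smallskip
\emph{Step 4. Counting components.}

Let $n^*$ be the largest number of components of $Z$ that meet a closed ball of radius $2D$ centered in $A^*$. It is at most $CD^2\max_{j\in J}n_j$. Lemma \ref{lem:local} gives
$$\|n^*\|_{2q}\le C_qD^2\log^2s\le C_q\log^6s.$$

From each of the $K$ components choose an arc that crosses $\mathbb A$. Number these disjoint arcs in cyclic order. In each of them choose a subarc that crosses $A^*$. On $\mathcal G$ these subarcs are admissible.

Keep the subarcs whose numbers are multiples of $n^*+1$. Between any two that we keep there are at least $n^*$ other arcs, in both cyclic directions. Suppose that two of them were within distance $2D$. The segment joining them would lie in $\mathbb A$, because $2D<s$. It would have to meet all the arcs between them in one of the two directions. It would then meet more than $n^*$ components, which is impossible.

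Therefore $K\le(n^*+1)(X+1)$ on $\mathcal G$, and $\|K1_{\mathcal G}\|_q\le C_q\log^6s$. Lemma \ref{lem:local} also gives $\|K\|_{2q}\le C_qs^2$, so
$$\|K1_{\mathcal G^c}\|_q\le C_qs^2\,\PP(\mathcal G^c)^{1/(2q)}\le C_q.$$
This proves the lemma. \qed

\section{Examples}

\subsection{Other invariant ensembles}
Multiply the component of $f$ in the spherical harmonics of degree $l$ by a weight $w_l\in[0,1]$. Suppose that $w_l\ge\gamma$ for $l\le\gamma d$, where $\gamma\in(0,1)$ is fixed. Then Theorems \ref{thm:depth} and \ref{thm:zipf} remain true, with constants depending on $\gamma$.

To see this, let $W$ be the span of the harmonics with $w_l>0$, with the norm for which the weighted polynomial is standard Gaussian. This norm is at least the $L^2$ norm, so \eqref{sample} holds. Taking $a_k=\lceil\gamma d/(4k^2)\rceil$ in Section \ref{sec:barrier} gives barriers that involve only harmonics of degree at most $\gamma d$, so \eqref{synth} holds. The variances of $f$ and $\nabla f$ stay bounded above and below. Besides invariance, the proofs use nothing else about the ensemble.

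\subsection{Windows of eigenspaces}
Lerario and Lundberg also consider the ensembles that use only the degrees $\alpha d\le l\le d$. For $\alpha>0$, and in particular for random spherical harmonics, we prove nothing. Every function in such a window has mean zero on each hemisphere when $d$ is even, so there is no positive barrier. The previous example does apply as soon as one adds any fixed positive multiple of an independent Fubini--Study polynomial.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:barrier}}\label{sec:barrier}
Let $\theta=\dist(y,x_j)/d$ and $a_k=\lceil d/(4k^2)\rceil$. Let $e\in\{0,1\}$ have the parity of $d$. Define
$$\psi_j(y)=2(\cos\theta)^e\prod_{k\ge1}\Big(\frac{\sin a_k\theta}{a_k\sin\theta}\Big)^2.$$
The factors with $a_k=1$ equal $1$. Each of the others is an even polynomial in $\cos\theta$ of degree $2(a_k-1)$. The total degree is at most $1+\pi^2d/12\le d$, and it has the parity of $d$. So $\psi_j\in W$. Clearly $\psi_j\ge0$ for $\theta\le\pi/2$.

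If $\theta\le1/d$ and $a_k\ge2$, then $a_k\theta\le1/(2k^2)$. The $k$th factor is then at least $1-1/(12k^4)$, and so $\psi_j\ge1$.

If $\theta\le\pi/2$, the $k$th factor is at most $\min\{1,(\pi/(2a_k\theta))^2\}$. This is at most $1/4$ for $k\le\sqrt{d\theta/(4\pi)}$, which gives the stated decay. The case $\theta\ge\pi/2$ follows by parity. \qed

\subsection{Proof of Lemma \ref{lem:local}}
We approximate $f$ by a polynomial of low degree, an idea used globally in \cite{DL}. Put $x=x_j$ and $\delta=e^{-3t}$.

First we show that, except with probability $Ce^{-t}$,
\begin{equation}\label{nondeg}
|\nabla f|\ge\delta\quad\text{at every point of $B(x,3)$ where $|f|\le\delta$.}
\end{equation}
Let $M=\delta^{-1/5}$. By \eqref{sample}, $\|f\|_{C^2(B(x,4))}\le M$ except with probability $C/M^2$. If this bound holds and \eqref{nondeg} fails, then $|f|+|\nabla f|\le CM\delta$ at some point of a fixed $\delta$-net of $B(x,3)$. This has probability at most $C\delta^{-2}(M\delta)^3$. Both bounds are $O(\delta^{2/5})$.

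Next, expand $f=\sum_kf_k$ into homogeneous terms in normal coordinates $v$ at $x$. Along a geodesic, $f$ is a stationary trigonometric polynomial with frequencies at most $1$. Hence $\EE f_k(v)^2\le C/k!^2$ for $|v|=1$. On the unit circle $f_k$ is a trigonometric polynomial of degree at most $k$, so its maximum is at most $\sqrt{2k+1}$ times its root mean square. If $P$ is the Taylor polynomial of degree $\lceil t\rceil$, then
$$\EE\sup_{|v|\le3}|f-P|\le C\sum_{k>t}\frac{\sqrt{2k+1}\,3^k}{k!}\le Ce^{-4t}.$$
So $|f-P|\le\delta/4$ on $B(x,3)$, except with probability $Ce^{-t}$.

Assume that both estimates hold. Let $V$ be the zero set of $P$ in the closed ball of radius $2$. By \eqref{nondeg}, following the gradient lines of $f$ to the zero level defines a continuous map $\pi:V\to Z$.

Let $z\in Z\cap Q_j$. The gradient line through $z$ between the levels $\pm\delta/2$ stays within distance $1/2$ of $z$, and $P$ changes sign along it. Hence $z\in\pi(V)$. It follows that $n_j$ is at most the number of components of $V$. This is $O(t^2)$ by the theorems of Harnack and B\'ezout. \qed

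\subsection{Standard facts}
Let $\nu$ be the standard Gaussian measure on a Euclidean space.

For a Borel set $E$ and a vector $w$, the Neyman--Pearson lemma gives
\begin{equation}\label{shift}
\Phi^{-1}(\nu(E+w))\ge\Phi^{-1}(\nu(E))-\|w\|.
\end{equation}

Gaussian concentration states that an $\ell$-Lipschitz function $Y$ satisfies $\nu\{Y-\EE Y>y\}\le e^{-y^2/(2\ell^2)}$ for $y\ge0$.

Finally, let $E$ be an increasing Borel event of finitely many independent real variables. Suppose that there are $k$ disjoint sets of variables whose values each guarantee $E$. The van den Berg--Kesten inequality states that this has probability at most $\PP(E)^k$. See \cite{vdBK}, and \cite{AGH} for continuous variables.

\end{document}
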